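\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathrm H}
\newcommand{\II}{\mathrm I}
\newcommand{\eps}{\varepsilon}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bF}{\mathbf F}
\newcommand{\bP}{\mathbf P}
\newcommand{\card}[1]{\lvert #1\rvert}

\title[The Optimal Exponent on Large Subsets]{Sumsets and Difference Sets on Large Subsets:\\
the Optimal Freiman--Ruzsa Exponent in Bounded Torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

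\begin{document}

\begin{abstract}
Write $\sigma(A)=\card{A+A}/\card A$ and $\delta(A)=\card{A-A}/\card A$.
Lin and Li showed that $\sigma(A)$ can be as large as $\delta(A)^{2-o(1)}$.
We prove that in abelian groups of bounded exponent this gap disappears on a
polynomially large subset. If $\min\{\sigma(A),\delta(A)\}\le K$, then there are
subgroups $V^-\le V^+$ with $[V^+:V^-]\le K^{O_\eps(1)}$ and an element $a$ such that
\[
 \frac{\card{A\cap(a+V^-)}}{\card{V^-}}\cdot\frac{\card{A\cap(a+V^+)}}{\card A}\ge K^{-1-\eps}.
\]
This is a polynomial Freiman--Ruzsa theorem with the optimal exponent $1$.
For polynomially large subsets of these groups, we deduce that the optimal exponent in the
sum--difference, Pl\"unnecke--Ruzsa and Balog--Szemer\'edi--Gowers inequalities is
also $1$. We also show that $A-A$ has density at least $K^{-\eps}$ in a coset of
polynomial size.
\end{abstract}

\maketitle

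\section{Introduction}\label{sec:introduction}

For a finite nonempty set $A$ in an abelian group $G$, put
\[
 \sigma(A)=\frac{\card{A+A}}{\card A},\qquad
 \delta(A)=\frac{\card{A-A}}{\card A},\qquad
 E(A)=\#\{a_1+a_2=a_3+a_4:a_i\in A\}.
\]
These three measures of additive structure control one another, but each comparison
costs a power. One has $\sigma\le\delta^2$ and $\delta\le\sigma^2$, and Lin and
Li~\cite{LinLi} proved that the first inequality, like the second, has the best
possible exponent. If $E(A)\ge\card A^3/K$, the Balog--Szemer\'edi--Gowers theorem
gives a polynomially large $A'\subseteq A$ with $\delta(A')\ll K^4$; see
Schoen~\cite{Schoen} and Reiher and Schoen~\cite{ReiherSchoen}.

The example of Lin and Li also exists in groups of exponent $12$. Let
$\Sigma=\{0,1,2,4,5,9\}\subset\Z/12\Z$ be their digit set, and let $B$ consist of the
nonzero vectors in two complementary $j$-dimensional subspaces of $\F_2^{2j}$. Then
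\[
 A=\bigl(\{0\}\times(\Z/12\Z)^d\bigr)\cup\bigl(B\times\Sigma^d\bigr)
\]
has $\sigma(A)\to4^j$ and $\delta(A)\to2^{j+1}-1$ as $d\to\infty$. Almost all of this
set is a subgroup. It is therefore natural to ask whether the lost powers can
always be recovered by passing to a subset of size $K^{-O(1)}\card A$.

Green and Tao~\cite{GreenTao} showed that a set of doubling $K$ in $\F_2^n$ has
density at least $1/(2K)$ in a coset of size $K^{-O(\sqrt K)}\card A$. The method of
Sanders~\cite{Sanders} makes the size quasipolynomial. Gowers, Green, Manners and
Tao~\cite{GGMT1,GGMT2} obtained polynomial size in all groups of bounded exponent, with
density $K^{-O(1)}$. Cohen~\cite{Cohen} then showed that a set $A\subset\F_2^n$ with
$\card{A+A}\le\card A^{2-\eta}$ has $\card A^{\eta-o(1)}$ points in a subspace of
dimension $O_\eta(\log\card A)$.

We obtain polynomial size and the optimal exponent at the same time. Throughout, $G$
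is an abelian group with $mG=0$, where $m\ge2$, and $0<\eps<1$. The letter $C$ denotes
a constant depending only on $m$ and $\eps$, which may change between statements.

\begin{theorem}\label{thm:main}
If $\min\{\sigma(A),\delta(A)\}\le K$, then there are finite subgroups $V^-\le V^+$ of
$G$ with $[V^+:V^-]\le K^C$ and an element $a\in A$ such that
\[
 \frac{\card{A\cap(a+V^-)}}{\card{V^-}}\cdot\frac{\card{A\cap(a+V^+)}}{\card A}\ge K^{-1-\eps}.
\]
Consequently $A'=A\cap(a+V^-)$ satisfies $\card{A'}\ge K^{-C-4}\card A$ and
\[
 \card{rA'-sA'}\le K^{1+\eps}\card{A'}\qquad\text{for all }r,s\ge0.
\]
In particular, $\max\{\sigma(A'),\delta(A')\}\le K^{1+\eps}$.
\end{theorem}

Large energy is enough for the density conclusion.

\begin{theorem}\label{thm:energy}
If $K\ge2$ and $E(A)\ge\card A^3/K$, then $A$ has density at least $K^{-1-\eps}/400$ in
a coset of a subgroup of size at least $K^{-C}\card A$. The part $A'$ of $A$ in this
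coset has $\sigma(A'),\delta(A')\le400K^{1+\eps}$.
\end{theorem}

The exponent $1$ cannot be lowered in either theorem. Fix $K$ and let $A$ be a random
subset of $\F_p^n$ of density $1/K$, with $n\to\infty$. Its doubling and difference
constants are $K+o(1)$, and its nontrivial Fourier coefficients are $o(1)$. If
$A'\subseteq A$ has relative density bounded below, then
\[
 E(A')\le\sum_{x,y,z\in A'}1_A(x+y-z)=(1/K+o(1))\card{A'}^3,
\]
so $\sigma(A'),\delta(A')\ge K-o(1)$.

The proof also gives a weak form of the polynomial Bogolyubov conjecture.

\begin{corollary}\label{cor:bogolyubov}
Let $\min\{\sigma(A),\delta(A)\}\le K$. Each of $A+A$ and $A-A$ has density at least
$K^{-\eps}$ in a coset of a subgroup of size at least $K^{-C}\card A$. Moreover,
$rA-rA$ contains a subgroup of size at least $K^{-C}\card A$ for some
$r\le2(1+2\log_2K)^{\eps}$.
\end{corollary}

Iterating the theorem of~\cite{GGMT1} gives the last conclusion with about $\log K$
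summands.

The proof rests on two entropy statements, one for sparse random variables and one for
dense ones. In characteristic $2$ the sparse statement is essentially Cohen's theorem.
We follow him in improving a ratio by comparing a variable with its sums and fibres, and
in finding a common subgroup by sampling. The square array and the three linear forms
in Section~\ref{sec:array} come from~\cite{GGMT2}. The main new step is the dense
statement, Proposition~\ref{prop:dense}.

\section{Proof}\label{sec:proof}

\subsection{Sources and two entropy statements}

All random variables take finitely many values, so we may assume that $G$ is finite.
For $V\le G$, let $\pi_V:G\to G/V$ be the quotient map and let $U_V$ be uniform on $V$
and independent of everything else. The \emph{deficiency of $X$ along $V$} is
\[
 \Delta_V(X)=\log\card V-\HH(X\mid\pi_VX)=\HH(X+U_V)-\HH(X),
\]
and we write $\Delta=\Delta_G$. The Ruzsa distance is
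$d[X;Y]=\HH(X'-Y')-\frac12\HH(X)-\frac12\HH(Y)$, where $X',Y'$ are independent copies of
$X,Y$. Note that $2d[X;U_V]=\Delta_V(X)+\HH(\pi_VX)$.

We use three known results.
\begin{itemize}
\item[(E1)] For independent $X,Y,Z$ one has
$\HH(X+Y+Z)-\HH(X+Y)\le\HH(X+Z)-\HH(X)$. This is the Kaimanovich--Vershik inequality;
see \cite[Appendix A]{GGMT1}.
\item[(E2)] If $Z_1+Z_2+Z_3=0$, then the average over $z\sim Z_3$ of
$d[(Z_1|Z_3=z);(Z_2|Z_3=z)]$ is at most
\[
 3\II(Z_1;Z_2)+2\HH(Z_3)-\HH(Z_1)-\HH(Z_2)=\II(Z_1;Z_2)+\II(Z_1;Z_3)+\II(Z_2;Z_3).
\]
This is the entropic Balog--Szemer\'edi--Gowers lemma \cite[Appendix A]{GGMT1}.
\item[(E3)] There is a constant $C_m$ such that for all $G$-valued $X,Y$ some subgroup
$V$ satisfies $\Delta_V(X)+\HH(\pi_VX)\le C_m\,d[X;Y]$, and the same bound with $Y$ on
the left. This is the entropic polynomial Freiman--Ruzsa theorem~\cite{GGMT2}.
\end{itemize}

A \emph{source} $\bX=(X;W)$ is a $G$-valued random variable $X$ together with side
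information $W$. We write $X_w$ for $X$ conditioned on $W=w$. Entropies and
deficiencies of sources are conditional on the side information, so that
$\HH(\bX)=\HH(X\mid W)$. Two sources are identified if their random conditional laws
have the same distribution modulo translations. To \emph{refine} a source is to enlarge
its side information. We use the following operations.
\begin{itemize}
\item The sum $\bX+\bY$ is $(X+Y;W,W')$, with $(X,W)$ and $(Y,W')$ independent. The sum
of $r$ copies of $\bX$ is $\bX^{*r}$.
\item The dilate $a\cdot\bX$ is $(aX;W)$, and $\pi_V\bX$ is $(\pi_VX;W)$.
\item The restriction $\bX|_V$ is $(X;W,\pi_VX)$, translated so as to be a source on $V$.
For $V'\le V$ it has $\Delta_{V'}(\bX|_V)=\Delta_{V'}(\bX)$.
\item For $r\ge2$, the fibre $\bF_r(\bX)$ is $(X_1;X_1+\dots+X_r,W_1,\dots,W_r)$, where
the $(X_i,W_i)$ are independent copies of $(X,W)$.
\end{itemize}

For $V'\le V$ we have
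\begin{equation}\label{eq:layer}
 \Delta_V(\bX)-\Delta_{V'}(\bX)=\log[V:V']-\HH(\pi_{V'}X\mid\pi_VX,W).
\end{equation}
This quantity is nonnegative and does not decrease under refinement. By (E1),
\begin{equation}\label{eq:dense-mono}
 \Delta_V(\bX+\bY)-\Delta_{V'}(\bX+\bY)\le\Delta_V(\bX)-\Delta_{V'}(\bX).
\end{equation}
Taking $V'=0$ shows that $\Delta_V$ itself has these properties.

Next define
\[
 s_V(\bX,\bY)=\HH(\pi_VX\mid X+Y,W,W'),\qquad
 s(\bX,\bY)=s_0(\bX,\bY)=\HH(\bX)+\HH(\bY)-\HH(\bX+\bY).
\]
Both are symmetric in $\bX$ and $\bY$. By (E1), $s$ does not decrease when a source is
added to either argument. For $V\le V'$, the chain rule gives
\begin{equation}\label{eq:sparse-mono}
 0\le s_V(\bX,\bY)-s_{V'}(\bX,\bY)\le\HH(\pi_V\bX)-\HH(\pi_{V'}\bX).
\end{equation}

\begin{proposition}[Sparse sources]\label{prop:sparse}
If $\HH(\bX),\HH(\bY)\le k$, then some $V\le G$ has $\log\card V\le Ck$ and
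$s(\pi_V\bX,\pi_V\bY)\le\eps k$.
\end{proposition}

\begin{proposition}[Dense sources]\label{prop:dense}
If $\Delta(\bX),\Delta(\bY)\le k$, then some $V\le G$ has $\log[G:V]\le Ck$ and
$\Delta_V(\bX+\bY)\le\eps k$.
\end{proposition}

Both are trivial for $k=0$. We prove them in
Sections~\ref{sec:array}--\ref{sec:dense} and deduce the theorems in
Section~\ref{sec:final}.

\subsection{A square array}\label{sec:array}

Let $t\ge2$, and let $(X_{ij},W_{ij})$, for $i,j\in\Z/t\Z$, be independent copies of
$\bX$. Let $R$ be the vector of row sums, $L$ the vector of column sums, $S$ the total
sum, and $\mathcal W$ the collection of all $W_{ij}$. Put
\[
 \iota_t(\bX)=\II(R;L\mid S,\mathcal W).
\]

\begin{lemma}\label{lem:array}
With $\bF_r=\bF_r(\bX)$, we have
\begin{align}
 \HH(\bX^{*t})+\sum_{r=2}^t\HH(\bF_r)&=t\HH(\bX),\label{eq:size}\\
 \HH(\bX^{*t^2})+\sum_{r=2}^t\HH(\bF_r^{*t})+\iota_t(\bX)&\le t\HH(\bX^{*t}).\label{eq:defect}
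\end{align}
\end{lemma}

\begin{proof}
The identity $\HH(\bF_r)=\HH(\bX)+\HH(\bX^{*(r-1)})-\HH(\bX^{*r})$ telescopes to
\eqref{eq:size}. For \eqref{eq:defect}, condition on $\mathcal W$ throughout. Then
\[
 t\HH(\bX^{*t})=\HH(R)=\HH(S)+\iota_t(\bX)+\HH(R\mid L).
\]
Expand $\HH(R\mid L)$ by the chain rule, and in each term condition further on all
entries of the earlier rows. When $r$ rows remain, knowing $L$ amounts to knowing the sum
of the last $r$ entries of each column. The resulting term is $\HH(\bF_r^{*t})$ for
$r\ge2$, and $0$ for $r=1$.
\end{proof}

Using $t$ independent copies of $\bX$, define the source
\[
 \bP(\bX)=\Bigl(\sum_{i=0}^{t-1}iX_i\,;\ \sum_{i=0}^{t-1}X_i,\ W_0,\dots,W_{t-1}\Bigr).
\]
Revealing $X_2,\dots,X_{t-1}$ shows that
\begin{equation}\label{eq:P-refine}
 \bF_2(\bX)\text{ is a refinement of }\bP(\bX).
\end{equation}

\begin{lemma}\label{lem:endgame}
Suppose that $tG=0$, and write $\bP(\bX)^{*t}=(Z;W)$. There are subgroups $V(w)$ such
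that
\[
 \E\bigl[\Delta_{V(W)}(Z_W)+\HH(\pi_{V(W)}Z_W)\bigr]\le(3C_t+1)\,\iota_t(\bX).
\]
\end{lemma}

\begin{proof}
Let $Q_l=\sum_{i+j+l=0}X_{ij}$ be the diagonal sums, and put
\[
 Z_1=\sum_iiR_i,\qquad Z_2=\sum_jjL_j,\qquad Z_3=\sum_llQ_l.
\]
Then $Z_1+Z_2+Z_3=0$. Any two of $R,L,Q$ are the row and column sums of a reindexed
array. So any two of them have mutual information $\iota=\iota_t(\bX)$ given
$(S,\mathcal W)$.

Apply (E2) conditionally on $(S,\mathcal W)$, and then (E3) for each value of
$T=(S,\mathcal W,Z_3)$. This gives subgroups $V_T$ such that, conditionally on $T$, the
average of $\Delta_{V_T}(Z_1)+\HH(\pi_{V_T}Z_1)$ is at most $3C_t\iota$.

Now refine $T$ to $(Q,\mathcal W)$. The second term does not increase. The first
increases by at most
$\II(Z_1;Q\mid T)\le\II(R;Q\mid S,\mathcal W)=\iota$. Each diagonal contains one entry
from each row, so $(Z_1;Q,\mathcal W)$ is the source $\bP(\bX)^{*t}$.
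\end{proof}

\subsection{From many subgroups to one}

The subgroups in Lemma~\ref{lem:endgame} depend on the side information. For a sum of
two sources this dependence can be removed.

\begin{lemma}\label{lem:global}
Let $\bX=(X;W)$ and $\bY=(Y;W')$ be independent sources, let $V(w,w')$ be subgroups, and
let $N\ge1$ be an integer.
\begin{enumerate}
\item Suppose that $\Delta(\bX),\Delta(\bY)\le k$, $\E\log[G:V(W,W')]\le\ell$ and
$\E\Delta_{V(W,W')}(X_W+Y_{W'})\le\eta$. Then some $V$ has $\log[G:V]\le3N^2\ell$ and
$\Delta_V(\bX+\bY)\le3\eta+6k/N$.
\item Suppose that $\HH(\bX),\HH(\bY)\le k$, $\E\log\card{V(W,W')}\le\ell$ and
$\E s_{V(W,W')}(X_W,Y_{W'})\le\eta$. Then some $V$ has $\log\card V\le3N^2\ell$ and
$s_V(\bX,\bY)\le3\eta+6k/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take fresh independent copies $W_1',W_2',\dots$ of $W'$ and put
$V_i(w)=\bigcap_{j\le i}V(w,W_j')$, with $V_0(w)=G$. The numbers
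$\E\Delta_{V_i(W)}(X_W)$ are nonincreasing and lie in $[0,k]$. For some $i<N$ the drop
from $i$ to $i+1$ is therefore at most $k/N$. Let $W'$ play the role of $W'_{i+1}$. By
\eqref{eq:dense-mono},
\[
 \E\Delta_{V_i(W)}(X_W+Y_{W'})
 \le\E\Delta_{V_i(W)\cap V(W,W')}(X_W+Y_{W'})+\frac kN\le\eta+\frac kN.
\]
The new subgroups do not depend on $w'$, and their expected logarithmic index is at most
$N\ell$.

Repeat the argument with the sources interchanged. That is, intersect the subgroups
$V_i(W_j)$ over fresh copies $W_j$ of $W$, and track the deficiency of $Y_{W'}$. We obtain
a random subgroup $V$, independent of $(W,W')$, with $\E\log[G:V]\le N^2\ell$ and
$\E\Delta_V(\bX+\bY)\le\eta+2k/N$. Markov's inequality completes the proof.

For (2), use sums of subgroups in place of intersections, track
$\HH(\pi_VX_W)$ and $\HH(\pi_VY_{W'})$, and use \eqref{eq:sparse-mono} in place of
\eqref{eq:dense-mono}.
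\end{proof}

\subsection{Extremal sequences}

We now consider sequences $(G_n,k_n,\bX_n)$ with $k_n>0$ and suppress the index $n$.
There are two settings. Each has a \emph{size} $\Lambda$ and a \emph{defect} $\Gamma_t$.

In the \emph{sparse setting}, $mG=0$ and
\[
 \Lambda(\bX)=\HH(\bX),\qquad\Gamma_t(\bX)=t\HH(\bX)-\HH(\bX^{*t}).
\]
A source is \emph{$J$-free} if $\HH(\bX)-\HH(\pi_V\bX)\le k/J$ whenever
$\log\card V\le Jk$. This property is preserved by refinement. A sequence is
\emph{regular} if $\Lambda(\bX)=O(k)$ and $\bX$ is $J$-free for some $J=J_n\to\infty$.

In the \emph{dense setting}, $pG=0$ for a fixed prime $p$, and
\[
 \Lambda(\bX)=\Delta(\bX),\qquad\Gamma_t(\bX)=\Delta(\bX^{*t}).
\]
A source is \emph{$J$-spread} if $\Delta(\bX)-\Delta_V(\bX)\le k/J$ whenever
$\log[G:V]\le Jk$. By \eqref{eq:dense-mono}, this property passes to $\bX^{*r}$. A source
is \emph{symmetric} if $a\cdot\bX=\bX$ for all $a\in\F_p^\times$. Sums, fibres and
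restrictions commute with dilation, so they preserve symmetry. A sequence is
\emph{regular} if $\Lambda(\bX)=O(k)$, $\bX$ is symmetric, and $\bX$ is $J$-spread for
some $J=J_n\to\infty$.

In both settings $0\le\Gamma_t\le t\Lambda$. Let $\theta_t$ be the supremum of
$\limsup\Gamma_t(\bX)/k$ over all regular sequences with $\Lambda(\bX)\le k$.

\begin{lemma}\label{lem:extremal}
The following hold in both settings.
\begin{enumerate}
\item Every regular sequence satisfies $\Gamma_t(\bX)\le\theta_t\Lambda(\bX)+o(k)$. We
call it \emph{$t$-extremal} if equality holds.
\item Some regular sequence has $\Lambda(\bX)\le k$ and $\Gamma_t(\bX)=\theta_tk+o(k)$.
Every such sequence is $t$-extremal.
\item Suppose that $\bX$ is $t$-extremal and that
$\bX^{*t},\bF_2(\bX),\dots,\bF_t(\bX)$ are regular. Then all of these are $t$-extremal,
and $\iota_t(\bX)=o(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
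If (1) failed along a subsequence, then $\Lambda(\bX)$ would be comparable to $k$ there.
Replacing $k$ by $\Lambda(\bX)$ preserves regularity and contradicts the definition of
$\theta_t$. The existence in (2) follows by a diagonal argument, and the second assertion
follows from (1).

For (3), Lemma~\ref{lem:array} gives, in either setting,
\[
 \Lambda(\bX^{*t})+\sum_{r=2}^t\Lambda(\bF_r)=t\Lambda(\bX),\qquad
 t\Gamma_t(\bX)+\iota_t(\bX)\le\Gamma_t(\bX^{*t})+\sum_{r=2}^t\Gamma_t(\bF_r).
\]
By (1), the last expression is at most
$t\theta_t\Lambda(\bX)+o(k)=t\Gamma_t(\bX)+o(k)$. Hence $\iota_t(\bX)=o(k)$, and each
application of (1) was an equality up to $o(k)$.
\end{proof}

\subsection{Sparse sources}

Here $t=m$, and we write $\Gamma=\Gamma_m$ and $\theta=\theta_m$. We shall use
\begin{equation}\label{eq:Gamma-s}
 \Gamma(\bX)=\sum_{r=1}^{m-1}s(\bX,\bX^{*r}),\qquad\text{whence}\qquad
 s(\bX,\bX)\le\Gamma(\bX)\le m\,s(\bX,\bX^{*(m-1)}).
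\end{equation}
Also $\Gamma(\bX)=\HH(X_1,\dots,X_m\mid X_1+\dots+X_m,W_1,\dots,W_m)$, so $\Gamma$ does not
increase under refinement.

\begin{lemma}\label{lem:sparse-zero}
In the sparse setting, $\theta=0$.
\end{lemma}

\begin{proof}
Take a $J$-free sequence $\bX$ as in Lemma~\ref{lem:extremal}(2), and put
$\bY=\bX^{*m}$. We first arrange that the four sources
\begin{equation}\label{eq:list}
 \bX,\qquad\bY,\qquad\bY^{*m},\qquad\sum_{i=0}^{m-1}i\cdot\bY
\end{equation}
are regular. Let $M=J^{1/3}$ and start with $V=0$. As long as the image in $G/V$ of one of
these sources is not $M$-free, enlarge $V$ by a factor at most $e^{Mk}$ so as to lower the
entropy of that image by more than $k/M$. The total entropy is $O(k)$, so the process
stops with $\log\card V=O(M^2k)\le Jk$. Thus $\HH(\pi_V\bX)=\HH(\bX)-o(k)$, and
$\Gamma(\pi_V\bX)\ge\Gamma(\bX)-o(k)$. We may replace $\bX$ by $\pi_V\bX$.

The fibres of $\bX$ and $\bY$, and the source $\bP=\bP(\bY)$, are refinements of sources
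in \eqref{eq:list}. They are therefore regular. Apply Lemma~\ref{lem:extremal}(3) to
$\bX$ and then to $\bY$. We find that $\iota_m(\bY)=o(k)$ and that $\bF_2(\bY)$ is
$m$-extremal. By \eqref{eq:Gamma-s},
\[
 \HH(\bF_2(\bY))=s(\bY,\bY)\ge s(\bX,\bX^{*(m-1)})\ge\theta k/m-o(k).
\]
Together with \eqref{eq:P-refine}, this gives
\begin{equation}\label{eq:sparse-lower}
 \Gamma(\bP)\ge\Gamma(\bF_2(\bY))\ge\theta^2k/m-o(k).
\end{equation}

Apply Lemma~\ref{lem:endgame} to $\bY$. Its subgroups satisfy
\[
 \E\log\card{V(W)}\le\HH(\bP^{*m})+\E\Delta_{V(W)}(Z_W)=O(k).
\]
Modulo these subgroups, $\bP^{*m}$ has average entropy $o(k)$, and hence so does its first
summand. Lemma~\ref{lem:global}(2) therefore applies to the pair $\bP,\bP^{*(m-1)}$ with
$\eta=o(k)$. For each fixed $N$ it gives $V$ with $\log\card V=O(N^2k)$ and
$s_V(\bP,\bP^{*(m-1)})\le O(k/N)+o(k)$. Since $\bP$ is regular,
\eqref{eq:sparse-mono} gives the same bound for $s(\bP,\bP^{*(m-1)})$.

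As $N$ is arbitrary, \eqref{eq:Gamma-s} yields $\Gamma(\bP)=o(k)$. Comparing with
\eqref{eq:sparse-lower}, we obtain $\theta=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
Otherwise, for every $n$ there is a counterexample with $C=n^2$. Let $\bZ$ be $\bX$ or
$\bY$ with probability $1/2$ each, the choice being part of the side information. As
above, at most $n$ enlargements produce $V$ with $\log\card V\le n^2k$ such that
$\pi_V\bZ$ is $n$-free. By Lemma~\ref{lem:sparse-zero} and \eqref{eq:Gamma-s},
\[
 s(\pi_V\bX,\pi_V\bY)\le4s(\pi_V\bZ,\pi_V\bZ)\le4\Gamma(\pi_V\bZ)=o(k),
\]
a contradiction.
\end{proof}

\subsection{Dense sources}\label{sec:dense}

Fibres of a spread source need not be spread. The next lemma repairs this by restricting
to a subgroup.

\begin{lemma}\label{lem:restrict}
Let $\bX$ be regular in the dense setting, with $\Delta(\bX)\le k$. There is a regular
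restriction $\bX'=\bX|_V$ such that
\begin{enumerate}
\item $\Delta(\bX')\le k$, and $\Delta(\bX'^{*r})\ge\Delta(\bX^{*r})-o(k)$ for $r\le2p$;
\item $\bF_r(\bX'^{*u})$ is regular whenever $r\ge2$ and $ur\le2p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\bX$ is $J$-spread, and put $M=J^{1/3}$ and
\[
 \phi_r(V)=\Delta\bigl((\bX|_V)^{*r}\bigr)\in[0,k].
\]
If $V'\le V$ and $\log[G:V']\le Jk$, then refinement and \eqref{eq:dense-mono} give
\begin{equation}\label{eq:phi}
 \phi_r(V')\ge\Delta_{V'}\bigl((\bX|_V)^{*r}\bigr)
 \ge\phi_r(V)-\bigl(\Delta_V(\bX)-\Delta_{V'}(\bX)\bigr)\ge\phi_r(V)-k/J.
\end{equation}
Start with $V=G$. As long as some $V'\le V$ with $\log[V:V']\le Mk$ increases
$\sum_{r\le2p}\phi_r$ by more than $k/M$, replace $V$ by $V'$. The process stops with
$\log[G:V]\le2pM^2k$. For large $n$, every $V'\le V$ with $\log[V:V']\le Mk$ has
$\log[G:V']\le Jk$. So $\bX'=\bX|_V$ is $M$-spread, and \eqref{eq:phi} proves (1).
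Moreover, \eqref{eq:phi} and the stopping rule give
\begin{equation}\label{eq:stable}
 \phi_r(V')\le\phi_r(V)+o(k)\qquad(r\le2p),
\end{equation}
uniformly for these $V'$.

Fix such a $V'$ and write $\pi=\pi_{V'}$. Let $Y_1,\dots,Y_r$ be independent copies of
$\bX'^{*u}$ with sum $S$, and condition on all their side information. Spreadness gives
$\HH(\pi Y_i)=\log[V:V']-o(k)$. Therefore
\begin{align*}
 \HH(S\mid\pi Y_1)
 &\ge\HH(\pi Y_2)+\HH(S\mid\pi Y_1,\dots,\pi Y_r)\\
 &\ge\log[V:V']-o(k)+\log\card{V'}-\phi_{ur}(V').
\end{align*}
On the other hand, $\HH(S)=\log\card V-\phi_{ur}(V)$. By \eqref{eq:stable},
$\II(\pi Y_1;S)=o(k)$, so $\HH(\pi Y_1\mid S)=\log[V:V']-o(k)$ uniformly in $V'$. In view
of \eqref{eq:layer}, this is the required spreadness of $\bF_r(\bX'^{*u})$. This fibre is
symmetric and has deficiency at most $2k$, so it is regular.
\end{proof}

\begin{lemma}\label{lem:dense-zero}
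In the dense setting, $\theta_p=\theta_2=0$.
\end{lemma}

\begin{proof}
First take $t=p$. Choose $\bX$ as in Lemma~\ref{lem:extremal}(2), and replace it by the
restriction from Lemma~\ref{lem:restrict}. It still has the properties in
Lemma~\ref{lem:extremal}(2). Part (3) of that lemma now gives
\begin{equation}\label{eq:dense-lower}
 \iota_p(\bX)=o(k),\qquad\Delta(\bX^{*p^2})=\theta_p^2k+o(k).
\end{equation}

Let $\bP=\bP(\bX)$. By \eqref{eq:P-refine}, $\Delta(\bP)\le\Delta(\bF_2(\bX))\le2k$. The
subgroups from Lemma~\ref{lem:endgame} satisfy $\E\Delta_{V(W)}(Z_W)=o(k)$ and
\[
 \E\log[G:V(W)]\le\Delta(\bP^{*p})+\E\HH(\pi_{V(W)}Z_W)=O(k).
\]
Apply Lemma~\ref{lem:global}(1) to $\bP$ and $\bP^{*(p-1)}$. For each fixed $N$, we obtain
$V$ with $\log[G:V]=O(N^2k)$ and $\Delta_V(\bP^{*p})\le O(k/N)+o(k)$.

The source $\bP^{*p}$ refines the sum of $p$ copies of $\sum_{i=1}^{p-1}i\cdot\bX$. By
symmetry, that sum is $\bX^{*p(p-1)}$. Since it is regular,
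\[
 \Delta(\bX^{*p^2})\le\Delta(\bX^{*p(p-1)})
 \le\Delta_V(\bX^{*p(p-1)})+o(k)\le O(k/N)+o(k).
\]
As $N$ is arbitrary, \eqref{eq:dense-lower} forces $\theta_p=0$.

Now take $t=2$, and again choose $\bX$ by Lemmas~\ref{lem:extremal}(2)
and~\ref{lem:restrict}. Fix $j$ with $p\le2^j<2p$. Apply Lemma~\ref{lem:extremal}(3)
successively to $\bX,\bX^{*2},\dots,\bX^{*2^{j-2}}$. It shows that each further doubling
multiplies the deficiency by $\theta_2$, up to $o(k)$. Hence
\[
 \theta_2^jk+o(k)=\Delta(\bX^{*2^j})\le\Delta(\bX^{*p})\le\theta_pk+o(k)=o(k),
\]
and $\theta_2=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
Suppose first that $m=p$ is prime, and that for every $n$ there is a counterexample with
$C=n^2$. Let $\bZ$ be obtained by choosing $\bX$ or $\bY$ with probability $1/2$ each and
dilating by a uniform element of $\F_p^\times$. Both choices are included in the side
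information. Then $\bZ$ is symmetric and $\Delta(\bZ)\le k$.

Start with $V=G$. As long as $\bZ|_V$ is not $n$-spread, shrink $V$ by a factor at most
$e^{nk}$ so as to lower $\Delta_V(\bZ)$ by more than $k/n$. This stops with
$\log[G:V]\le n^2k$. By Lemma~\ref{lem:dense-zero},
\[
 \Delta_V(\bX+\bY)\le4(p-1)^2\Delta_V(\bZ^{*2})
 \le4(p-1)^2\Delta\bigl((\bZ|_V)^{*2}\bigr)=o(k),
\]
a contradiction.

For composite $m$ we use induction. Let $p\mid m$ be prime and put $G'=pG$, so that
$(m/p)G'=0$. The induction hypothesis for $\bX|_{G'}$ and $\bY|_{G'}$ gives $V_1\le G'$
with $\log[G':V_1]=O(k)$ and $\Delta_{V_1}(\bX+\bY)\le\eps k/2$.

The group $V_1$ is the common kernel of at most $\log_2[G':V_1]$ characters of $G'$. Extend
these characters to $G$, and let $G_1$ be the common kernel of the extensions. Then
$G_1\cap G'=V_1$ and $\log[G:G_1]\le(\log_2m)\log[G':V_1]$. The quotient $G_1/V_1$ embeds
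in $G/pG$.

Apply the prime case to the images of $\bX|_{G_1}$ and $\bY|_{G_1}$ in $G_1/V_1$, whose
deficiencies are at most $k$. By \eqref{eq:layer} and refinement, we obtain
$V_1\le V\le G_1$ with $\log[G_1:V]=O(k)$ and
\[
 \Delta_V(\bX+\bY)-\Delta_{V_1}(\bX+\bY)\le\eps k/2.
\]
This $V$ has the required properties.
\end{proof}

\subsection{The final estimates}\label{sec:final}

\begin{theorem}\label{thm:entropy}
Let $X,Y$ be independent, with $d[X;Y]\le k$ or $d[X;-Y]\le k$. There are subgroups
$V^-\le V^+$ with $\log[V^+:V^-]\le Ck$ and $\log\card{V^-}\ge\HH(X)-Ck$ such that, for
both signs,
\begin{align}
 \Delta_{V^-}(X\pm Y)&\le\eps k,\label{eq:flat}\\
 \HH(\pi_{V^+}(X\pm Y))&\ge\HH(\pi_{V^+}X)+\HH(\pi_{V^+}Y)-\eps k.\label{eq:direct}
\end{align}
Consequently
\begin{equation}\label{eq:lossless}
 \Delta_{V^-}(X)+\HH(\pi_{V^+}Y)\le\HH(X\pm Y)-\HH(X)+2\eps k.
\end{equation}
\end{theorem}

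\begin{proof}
By (E3), there is a subgroup $G_0$ such that
\[
 \Delta_{G_0}(X),\quad\Delta_{G_0}(Y),\quad\HH(\pi_{G_0}X),\quad\HH(\pi_{G_0}Y)
\]
are all at most $C_mk$. In particular, $\log\card{G_0}\ge\HH(X)-C_mk$. Let $\bX$ be $X$
with no side information, and let $\bY$ be $Y$ multiplied by a uniform sign, with the sign
as side information.

Apply Proposition~\ref{prop:dense} to $\bX|_{G_0},\bY|_{G_0}$ and
Proposition~\ref{prop:sparse} to $\pi_{G_0}\bX,\pi_{G_0}\bY$. In both, use $C_mk$ in place
of $k$ and $\eps/(2C_m)$ in place of $\eps$. This gives $V^-\le G_0\le V^+$ satisfying
\eqref{eq:flat} and \eqref{eq:direct}.

For $Z=X\pm Y$, the definition of deficiency gives
\[
 \HH(Z)-\HH(X)=\Delta_{V^-}(X)-\Delta_{V^-}(Z)+\HH(\pi_{V^-}Z)-\HH(\pi_{V^-}X).
\]
By (E1), the last difference is at least $\HH(\pi_{V^+}Z)-\HH(\pi_{V^+}X)$. Now use
\eqref{eq:flat} and \eqref{eq:direct}.
\end{proof}

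\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X,Y$ be independent and uniform on $A$. Apply Theorem~\ref{thm:entropy} with
$k=\log K$ and with $\eps/2$ in place of $\eps$. For the appropriate sign, the right side
of \eqref{eq:lossless} is at most $(1+\eps)\log K$. The left side is the average over
$a\in A$ of
\[
 \log\frac{\card{V^-}}{\card{A\cap(a+V^-)}}+\log\frac{\card A}{\card{A\cap(a+V^+)}}.
\]
So some $a$ satisfies the first assertion.

Both factors in that assertion are at most $1$, so both are at least $K^{-1-\eps}$. Thus
$\card{V^+}\ge K^{-2}\card A$ and $\card{A'}\ge K^{-2}\card{V^-}\ge K^{-C-4}\card A$.
Finally, $rA'-sA'$ lies in a coset of $V^-$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
We begin with the usual sifting argument. Put $A_x=A\cap(A+x)$ and $\rho(x)=\card{A_x}$,
and let
\[
 S=\{x:\rho(x)\ge\card A/(100K)\}.
\]
Since $\sum\rho(x)=\card A^2$ and $\sum\rho(x)^2=E(A)$, we have $\card S\le100K\card A$
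and $\sum_{x\in S}\card{A_x}^2\ge0.99E(A)$.

Call $(a,a')\in A^2$ \emph{bad} if $a-a'\notin S$. Each pair $(a,a')$ lies in exactly
$\rho(a-a')$ of the sets $A_x^2$. Hence these sets contain at most $E(A)/100$ bad pairs in
total. So some $B=A_x$ with $x\in S$ has at most $\card B^2/99$ bad pairs.

Let $B'$ consist of those $b\in B$ for which $(b,c)$ is bad for at most $\card B/4$
elements $c\in B$. Then $\card{B'}\ge\frac{95}{99}\card B$. For $b,b'\in B'$, at least
$\card B/2$ choices of $c$ make both terms of $b-b'=(b-c)-(b'-c)$ lie in $S$. Therefore
\[
 \delta(B')\le\frac{2\card S^2}{\card B\card{B'}}\le10^9K^4\le K^{34}.
\]

Let $X,Y$ be independent and uniform on $B'$, and put $Z=X-Y$. Then
$\mathbb P(Z\in S)\ge1/2$. Theorem~\ref{thm:entropy} gives a subgroup $V$ with
$\card V\ge K^{-C}\card A$ and $\Delta_V(Z)\le(\eps/2)\log K$. Let $\beta$ be the largest
density of $S$ in a coset of $V$. Conditioning on whether $Z\in S$ gives
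\[
 \HH(Z\mid\pi_VZ)\le\log2+\log\card V+\tfrac12\log\beta,
\]
so $\beta\ge K^{-\eps}/4$. For a coset $y+V$ attaining this density,
\[
 \sum_{a\in A}\card{A\cap(a-y+V)}=\sum_{x\in y+V}\rho(x)\ge\frac{\beta\card V\card A}{100K}.
\]
Thus $A$ has density at least $K^{-1-\eps}/400$ in some coset of $V$. The bounds on
$\sigma(A')$ and $\delta(A')$ follow at once.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bogolyubov}]
If $Z$ is supported on a set whose density in every coset of $V$ is at most $\beta$, then
$\Delta_V(Z)\ge\log(1/\beta)$. The first assertion therefore follows from
\eqref{eq:flat}.

For the second, Theorem~\ref{thm:main} shows that $A$ has density at least $e^{-k}$, with
$k=2\log K$, in a coset of a subgroup $V_0$ of size at least $K^{-O(1)}\card A$. Put
$\eta=2^{-1/\eps}$. Applying Proposition~\ref{prop:dense} repeatedly, we find subgroups
$V_0\ge V_1\ge\cdots$ with $\log[V_j:V_{j+1}]=O(\eta^jk)$ such that the $2^j$-fold sumset
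of $A$ has density at least $\exp(-\eta^jk)$ in a coset of $V_j$.

Take the least $j$ with $\eta^jk<\log2$, and put $r=2^j$. Then $rA$ has density greater
than $1/2$ in a coset of $V_j$, so $rA-rA\supseteq V_j$. Also $\log[V_0:V_j]=O(k)$ and
$r\le2(1+2\log_2K)^\eps$.
\end{proof}

\section{Use of AI Tools}\label{sec:ai-tools}

The arguments and text of this paper were produced by an AI language model. The proofs use
no computer calculation and have not been formally verified. Their only external inputs
are (E1)--(E3) and basic entropy inequalities. Table~\ref{tab:comparison} compares the
result with earlier work.

\begin{table}[ht]
\centering
\caption{Cosets in which a set $A$ of doubling $K$ is dense.}
\label{tab:comparison}
\small
\begin{tabular}{@{}llll@{}}
\toprule
Reference & Groups & Coset size $/\,\card A$ & Density of $A$\\
\midrule
Green--Tao~\cite{GreenTao} & $\F_2^n$ & $K^{-O(\sqrt K)}$ & $1/(2K)$\\
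Sanders's method~\cite{Sanders} & $\F_2^n$ & $\exp(-(\log2K)^{O(1)})$ & $\gg1/K$\\
Gowers et al.~\cite{GGMT1,GGMT2} & bounded exponent & $K^{-O(1)}$ & $K^{-O(1)}$\\
Theorem~\ref{thm:main} & bounded exponent & $K^{-O_\eps(1)}$ & $K^{-1-\eps}$\\
\bottomrule
\end{tabular}
\end{table}

\section{Conclusion}\label{sec:conclusion}

In a group of bounded exponent, any one of the conditions $\sigma(A)\le K$,
$\delta(A)\le K$ and $E(A)\ge\card A^3/K$ produces a polynomially large subset whose
iterated sums and differences all grow by a factor $O(K^{1+\eps})$. The exponent $1$ is
optimal. Theorem~\ref{thm:entropy} also shows where sums and differences can disagree. Up
to $\eps k$ in entropy, both are uniform along $V^-$ and both are direct modulo $V^+$.
Their discrepancy is thus confined to the section $V^+/V^-$, which has only $K^{O_\eps(1)}$
elements.

Three limitations remain. Our compactness argument gives no explicit value of $C$. We do
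not replace the factor $K^\eps$ by a constant, so the polynomial Bogolyubov conjecture does
not follow. Finally, Lemma~\ref{lem:endgame} uses torsion. Over $\Z$ a bound for
$\card{rA'-sA'}$ that is uniform in $r$ and $s$ is impossible, and we do not determine the
optimal exponents on large subsets there.

\begin{thebibliography}{9}

\bibitem{Cohen}
A.~Cohen, \emph{Moderate-doubling sets in $\F_2^n$ intersect subspaces}, preprint, 2025.

\bibitem{GGMT1}
W.~T. Gowers, B.~Green, F.~Manners, and T.~Tao, \emph{On a conjecture of Marton},
Ann. of Math. (2) \textbf{201} (2025), 515--549.

\bibitem{GGMT2}
W.~T. Gowers, B.~Green, F.~Manners, and T.~Tao, \emph{Marton's conjecture in abelian
groups with bounded torsion}, arXiv:2404.02244.

\bibitem{GreenTao}
B.~Green and T.~Tao, \emph{A note on the Freiman and Balog--Szemer\'edi--Gowers theorems
in finite fields}, J. Aust. Math. Soc. \textbf{86} (2009), 61--74.

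\bibitem{LinLi}
H.~Lin and S.~Li, \emph{Settling the optimal exponent relating sumsets and difference
sets}, arXiv:2607.27199.

\bibitem{ReiherSchoen}
C.~Reiher and T.~Schoen, \emph{Note on the theorem of Balog, Szemer\'edi, and Gowers},
Combinatorica \textbf{44} (2024), 691--698.

\bibitem{Sanders}
T.~Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE \textbf{5} (2012), 627--655.

\bibitem{Schoen}
T.~Schoen, \emph{New bounds in Balog--Szemer\'edi--Gowers theorem}, Combinatorica
\textbf{35} (2015), 695--701.

\end{thebibliography}

\end{document}
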